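# The category and the Schwarz genus of unordered Euclidean configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(k)$ be the least base-$p$ digit sum of $k$, taken over all primes $p$. For all $n\ge2$ and $k\ge1$ we prove that the covering $F(\mathbb R^n,k)\to B(\mathbb R^n,k)$ has sectional category $(n-1)(k-r(k))$, and that $B(\mathbb R^n,k)$ has Lusternik–Schnirelmann category $(n-1)(k-r(k))+r(k)-1$. In particular, Roth's conjecture $\operatorname{cat}B(\mathbb R^n,k)=(n-1)(k-1)$ fails whenever $n\ge3$ and $k>1$ is not a prime power. The case $n=2$ determines the Schwarz genus of the root covering of complex polynomials in every degree. We prove the corresponding formulas for all coloured configuration spaces of $\mathbb R^n$.

## 1. Introduction

Let $F(\mathbb R^n,k)$ be the space of ordered $k$-tuples of distinct points of $\mathbb R^n$, and let
$$\pi^n_k\colon F(\mathbb R^n,k)\to B(\mathbb R^n,k)=F(\mathbb R^n,k)/\Sigma_k$$
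be the quotient map. An open subset of a space $X$ is *categorical* if its inclusion into $X$ is null-homotopic. The category $\operatorname{cat}X$ is the least $m$ such that $m+1$ categorical open sets cover $X$. The sectional category $\operatorname{secat}$ of a fibration is the least $m$ such that its base is covered by $m+1$ open sets admitting sections. The Schwarz genus is $\operatorname{secat}+1$.

Write $D_p(k)$ for the sum of the base-$p$ digits of $k$, and put
$$r(k)=\min_{p\text{ prime}}D_p(k).$$
Thus $r(k)=1$ exactly when $k$ is $1$ or a prime power.

### Previous results

Roth [Ro, Theorem 1.4] proved
$$(n-1)(k-D_2(k))\le\operatorname{secat}\pi^n_k\le\operatorname{cat}B(\mathbb R^n,k)\le(n-1)(k-1).$$
He showed that both invariants attain the upper bound when $k$ is a power of $2$, when $k=3$, and when $k$ is prime and $n$ is odd. He also proved $\operatorname{cat}B(\mathbb R^2,k)=k-1$. He conjectured that $\operatorname{cat}B(\mathbb R^n,k)=(n-1)(k-1)$ for all $n$ and $k$ [Ro, Conjecture 1.3].

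The best previous lower bound for either invariant, apart from the value of $\operatorname{cat}B(\mathbb R^2,k)$, is
$$\operatorname{secat}\pi^n_k\ge(n-1)(k-r(k)).\tag{1}$$
It is due to Vassiliev [Va] for $n=2$ and to Karasev [Ka, Theorem 9] in general. It settles the case where $k$ is a prime power; see also Blagojević, Lück and Ziegler [BLZ, Theorem 8.4].

The upper bound had been improved for the sectional category in the plane. De Concini, Procesi and Salvetti [DPS] proved $\operatorname{secat}\pi^2_6=4$. Arone [Ar] proved $\operatorname{secat}\pi^2_k\le k-2$ when $k$ is neither a prime power nor twice a prime power. To my knowledge, neither invariant had been determined in any case with $n\ge3$ and $r(k)>1$.

### New results

We determine both invariants in all cases. For $n=1$ both are zero, because $B(\mathbb R,k)$ is contractible.

**Theorem A.** *For all $n\ge2$ and $k\ge1$,*
$$\operatorname{secat}\pi^n_k=(n-1)(k-r(k)),\qquad \operatorname{cat}B(\mathbb R^n,k)=(n-1)(k-r(k))+r(k)-1.$$

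This is the case $\ell=1$ of a theorem on configurations of points of $\ell$ colours.

**Theorem B.** *Let $n\ge2$, let $k=k_1+\dots+k_\ell$ with all $k_j\ge1$, and let $Y=\Sigma_{k_1}\times\dots\times\Sigma_{k_\ell}\le\Sigma_k$. Put*
$$r=\min_{p\text{ prime}}\ \sum_{j=1}^{\ell}D_p(k_j).$$
*Then*
$$\operatorname{secat}\big(F(\mathbb R^n,k)\to F(\mathbb R^n,k)/Y\big)=(n-1)(k-r),$$
$$\operatorname{cat}\big(F(\mathbb R^n,k)/Y\big)=(n-1)(k-r)+r-1.$$

Of the four inequalities in Theorem A, the lower bound on $\operatorname{secat}$ is (1). The upper bound on $\operatorname{secat}$ and both bounds on $\operatorname{cat}$ are new. They have the following consequences.

1. **Roth's conjecture is false.** For $n\ge2$, the conjectured value exceeds the true one by exactly $(n-2)(r(k)-1)$. The smallest counterexample is $\operatorname{cat}B(\mathbb R^3,6)=9$, where the conjecture predicts $10$.

2. **Vassiliev's bound is sharp in every degree.** The covering of the space of monic complex polynomials of degree $k$ with distinct roots by the orderings of their roots has Schwarz genus $k-r(k)+1$. For $k=2p^a$ with $p$ odd and $a\ge1$, the family not covered by Arone's theorem, the genus is $k-1$. Smale [Sm] used this genus to bound the branching complexity of root-finding algorithms from below. We determine the genus, and make no claim about the exact complexity.

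3. **The two invariants differ by $r(k)-1$ for every $n\ge2$.** This difference is unbounded (Section 7).

The upper bound on $\operatorname{secat}$ comes from a reduction to subgroups of index prime to $p$, which is valid in the stable range (Sections 3 and 4). An inequality of Dranishnikov then bounds $\operatorname{cat}$ from above (Section 5). For the matching lower bound we construct $r-1$ cohomology classes, with coefficients in complexes of sheaves, that vanish on categorical sets and have nonzero product with the class detecting (1) (Section 6).

## 2. Preliminaries

Fix $n\ge2$, and write $d=n-1$ and $F_k=F(\mathbb R^n,k)$.

For a finite group $G$, let $E_mG$ be the join of $m+1$ copies of $G$. It is an $m$-dimensional, $(m-1)$-connected free $G$-complex. We use two standard facts [Sc, CLOT].

**(S1)** If $G$ acts freely on a paracompact Hausdorff space $E$, then $\operatorname{secat}(E\to E/G)\le m$ if and only if there is a $G$-map $E\to E_mG$. In that case, every class of $H^j(BG)$ with $j>m$ pulls back to zero on $E/G$.

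**(S2)** If $E$ is a connected manifold with a free $G$-action and $H\le G$, then
$$\operatorname{secat}(E\to E/H)\le\operatorname{secat}(E\to E/G),\qquad \operatorname{cat}(E/H)\le\operatorname{cat}(E/G).$$

We also use three published facts about configuration spaces.

**(C1)** The space $F_k$ has a $\Sigma_k$-equivariant deformation retract $K_k$ which is a finite regular free $\Sigma_k$-CW complex of dimension $d(k-1)$ [BZ, Section 3].

**(C2)** The space $F_k$ is $(d-1)$-connected [FN]. Let $A_{ij}\in H^d(F_k)$ be the pullback of the generator of $H^d(S^d)$ along $x\mapsto(x_i-x_j)/|x_i-x_j|$. Then $A_{ij}^2=0$. Over any field, the monomials
$$A_{i_1j_1}\cdots A_{i_aj_a}\qquad(a\ge0,\quad i_1<\dots<i_a,\quad j_b<i_b\text{ for all }b)$$
form a basis of $H^*(F_k)$ [Co].

**(C3)** If $q$ is a power of the prime $p$, then some class in $H^{d(q-1)}(B\Sigma_q;\mathbb F_p\otimes\mathrm{sgn}^{\otimes d})$ has nonzero pullback to $F_q/\Sigma_q$. This is [Ka, Lemma 6], extending [Va]. The class is the Euler class of $d$ copies of the standard $(q-1)$-dimensional representation. Its nonvanishing also follows from the cellular calculation in [BZ].

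## 3. Equivariant maps in the stable range

Özaydin [Oz] used the transfer to Sylow subgroups to kill a primary obstruction. We need to kill many obstructions at once, so we use the transfer in stable homotopy. Stable obstruction theory for sections of general fibrations is developed by Klein and Williams [KW, Section 3], and a related transfer argument for sphere bundles appears in Crabb [Cr, Section 4]. We give a direct proof of the statement we need.

**Proposition 3.1.** *Let $G$ be a finite group and $m\ge1$. Let $Z$ be an $(m-1)$-connected finite $G$-CW complex, and let $K$ be a finite free $G$-CW complex with $\dim K\le2m-1$. Suppose that for every prime $p$ there are a subgroup $H\le G$ of index prime to $p$ and an $H$-map $K\to Z$. Then there is a $G$-map $K\to Z$.*

*Proof.* Write $Q=\Omega^\infty\Sigma^\infty$, and let $Z_+$ be $Z$ with a disjoint base point. The group $G$ acts trivially on all loop and suspension coordinates. The map $Z_+\to S^0$ that collapses $Z$ to the non-base point induces $G$-invariant maps
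$$\varepsilon\colon\Omega^\nu\Sigma^\nu(Z_+)\to\Omega^\nu S^\nu,\qquad \varepsilon\colon Q(Z_+)\to QS^0 .$$

**Step 1: a stable replacement for $Z$.** Let $T$ be the homotopy fibre of $\varepsilon\colon Q(Z_+)\to QS^0$ over the point $\mathrm{id}\in QS^0$. It is a $G$-space. The inclusion $Z\to Q(Z_+)$ lands in $\varepsilon^{-1}(\mathrm{id})$, so it defines a $G$-map $\eta\colon Z\to T$.

We claim that $\eta$ is $(2m-1)$-connected as an ordinary map. Forget the action and choose a base point of $Z$. The stable splitting $\Sigma^\infty Z_+\simeq\Sigma^\infty Z\vee\Sigma^\infty S^0$ gives a weak equivalence
$$Q(Z_+)\to QZ\times QS^0$$
whose second component is $\varepsilon$. Hence $T\to QZ$ is a weak equivalence. Its composite with $\eta$ is the stabilization map $Z\to QZ$, which is $(2m-1)$-connected by the Freudenthal theorem. This proves the claim.

Since $K$ is free and $\dim K\le2m-1$, any $G$-map $K\to T$ lifts through $\eta$ up to $G$-homotopy, by induction over the orbits of cells. It therefore suffices to construct a $G$-map $K\to T$.

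**Step 2: the transfer of an $H$-map.** Let $f\colon K\to Z$ be an $H$-map. For large $\nu$, choose an embedding $h\colon K/H\to\mathbb R^\nu$. By compactness we can rescale $h$ so that distinct points in a fibre of $K/H\to K/G$ have images at distance greater than $2$. For $x\in K$ and $gH\in G/H$, put
$$c_{gH}(x)=h(Hg^{-1}x)\in\mathbb R^\nu,\qquad z_{gH}(x)=g\,f(g^{-1}x)\in Z .$$
Both depend only on the coset $gH$. As the action on $K$ is free, the unit balls about the $[G:H]$ points $c_{gH}(x)$ are disjoint.

Fix an orientation-preserving homeomorphism $\varphi$ from the open unit ball onto $\mathbb R^\nu$. Define a based map $\theta_f(x)\colon S^\nu\to S^\nu\wedge Z_+$ by
$$\theta_f(x)(u)=\varphi\big(u-c_{gH}(x)\big)\wedge z_{gH}(x)\qquad\text{if }|u-c_{gH}(x)|<1,$$
sending all other points to the base point. For $\gamma\in G$ we have
$$c_{\gamma gH}(\gamma x)=c_{gH}(x),\qquad z_{\gamma gH}(\gamma x)=\gamma\,z_{gH}(x).$$
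Thus $\theta_f\colon K\to\Omega^\nu\Sigma^\nu(Z_+)$ is a $G$-map. For every $x$, the self-map $\varepsilon\theta_f(x)$ of $S^\nu$ has degree $[G:H]$.

**Step 3: degree one.** By hypothesis there are finitely many subgroups $H_i$, $H_i$-maps $f_i\colon K\to Z$, and integers $a_i$ with $\sum_i a_i[G:H_i]=1$. Use a common $\nu$, and form $\theta=\sum_i a_i\theta_{f_i}$ by concatenating and reversing loops. These operations commute with the $G$-action. So $\theta\colon K\to\Omega^\nu\Sigma^\nu(Z_+)$ is a $G$-map, and every $\varepsilon\theta(x)$ has degree $1$.

The invariant map $\varepsilon\theta$ descends to a map $\alpha\colon K/G\to\Omega^\nu_1S^\nu$, where $\Omega_1^\nu S^\nu$ is the space of based self-maps of degree $1$. Under composition this is a path-connected topological monoid, so $[K/G,\Omega^\nu_1S^\nu]$ is a group. Choose $\alpha'\colon K/G\to\Omega^\nu_1S^\nu$ and a homotopy from $b\mapsto\alpha(b)\circ\alpha'(b)$ to the constant map at $\mathrm{id}$. The $G$-map
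$$x\longmapsto\theta(x)\circ\alpha'(Gx),$$
together with this homotopy, is a $G$-map $K\to T$. ∎

## 4. The upper bound on the sectional category

Keep the notation of Theorem B, and put $s=d(k-r)$.

For a prime $p$, split the $k_j$ labels of colour $j$ into $D_p(k_j)$ blocks whose sizes are powers of $p$, according to the base-$p$ expansion of $k_j$. Altogether we obtain $t=\sum_jD_p(k_j)$ blocks, of sizes $q_1,\dots,q_t$. Put
$$Y_p=\Sigma_{q_1}\times\dots\times\Sigma_{q_t}\le Y.$$
Legendre's formula $v_p(a!)=(a-D_p(a))/(p-1)$ shows that $|Y|$ and $|Y_p|$ both have $p$-adic valuation $(k-t)/(p-1)$. Hence $[Y:Y_p]$ is prime to $p$.

The next lemma shows that our problem always lies in the stable range.

**Lemma 4.1.** *If $k>\ell$, then $k-\ell<2(k-r)$.*

*Proof.* For every $a\ge1$,
$$2(a-D_2(a))=2v_2(a!)\ge2\lfloor a/2\rfloor+2\lfloor a/4\rfloor\ge a-1.$$
The last inequality is strict unless $a\in\{1,3\}$. If some $k_j\notin\{1,3\}$, summing over $a=k_1,\dots,k_\ell$ gives the result. Otherwise $D_3(k_j)=1$ for all $j$, so $r=\ell$, and the result follows from $k>\ell$. ∎

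**Proposition 4.2.** $\operatorname{secat}(F_k\to F_k/Y)\le s$.

*Proof.* If $k=\ell$, then $Y$ is trivial and there is nothing to prove. Suppose $k>\ell$, and let
$$K=K_{k_1}\times\dots\times K_{k_\ell}.$$
This is a finite free $Y$-complex of dimension $d(k-\ell)$. By Lemma 4.1, $s\ge1$ and $\dim K\le2s-1$.

Let $p$ be any prime. Restricting a configuration to each block, and using (C1), gives $Y_p$-maps
$$K\hookrightarrow\prod_{j=1}^\ell F_{k_j}\longrightarrow\prod_{i=1}^tF_{q_i}\longrightarrow\prod_{i=1}^tK_{q_i}.$$
The last space is a free $Y_p$-complex of dimension $d(k-t)\le s$. It therefore admits a $Y_p$-map to the $(s-1)$-connected space $E_sY$. So for every prime $p$ there is a $Y_p$-map $K\to E_sY$.

Proposition 3.1, with $m=s$ and $Z=E_sY$, now gives a $Y$-map $K\to E_sY$. Precompose it with the $Y$-map $F_k\to\prod_jF_{k_j}\to K$, and apply (S1). ∎

## 5. The upper bound on the category

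For universal coverings, the following inequality is due to Dranishnikov [Dr, Section 3.1]. We include a short proof.

**Lemma 5.1.** *Let $X$ be a finite connected simplicial complex of dimension $N$, and let $d\ge1$. Suppose $\widehat X\to X$ is a covering with $(d-1)$-connected total space and with sectional category at most $s$, where $s\le N$. Then*
$$\operatorname{cat}X\le s+\lfloor(N-s)/d\rfloor.$$

*Proof.* Let $U_0,\dots,U_s$ be an open cover by sets admitting sections. Subdivide $X$ so finely that the closed star of each vertex $v$ lies in some $U_{c(v)}$. For a simplex $\tau$, let $C(\tau)$ be the set of values of $c$ on its vertices, and put
$$j(\tau)=|C(\tau)|-1,\qquad b(\tau)=\dim\tau-j(\tau),\qquad w(\tau)=j(\tau)+\lfloor b(\tau)/d\rfloor.$$
Adding a vertex to $\tau$ increases exactly one of $j(\tau)$ and $b(\tau)$ by $1$, and leaves the other unchanged. The function $j\mapsto j+\lfloor(N-j)/d\rfloor$ is nondecreasing, so
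$$0\le w(\tau)\le W:=s+\lfloor(N-s)/d\rfloor.$$

For $0\le a\le W$, let $L_a$ be the full subcomplex of the barycentric subdivision spanned by the barycentres of the simplices $\tau$ with $w(\tau)=a$. The union $O_a$ of the open stars of its vertices deformation retracts onto $L_a$. The open sets $O_0,\dots,O_W$ cover $X$. So it suffices to show that each inclusion $L_a\to X$ is null-homotopic.

A simplex of $L_a$ is a chain $\tau_0\subsetneq\dots\subsetneq\tau_m$ on which $w$ is constant. Both $j$ and $\lfloor b/d\rfloor$ are nondecreasing along the chain, so both are constant. This has two consequences.

- The integers $b(\tau_i)$ strictly increase within a set of $d$ consecutive integers. Hence $\dim L_a\le d-1$.
- The set $C(\tau)$ is constant on each component of $L_a$. That component lies in $U_i$ for every $i$ in this set.

By the second point, the inclusion $L_a\to X$ lifts to $\widehat X$. By the first, the lift is null-homotopic. ∎

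**Corollary 5.2.** *In the notation of Theorem B, $\operatorname{cat}(F_k/Y)\le d(k-r)+r-1$.*

*Proof.* Apply Lemma 5.1 to the covering $K_k\to K_k/Y$, with the base triangulated. Here $N=d(k-1)$ by (C1), the total space is $(d-1)$-connected by (C2), and we may take $s=d(k-r)$ by Proposition 4.2. Then $(N-s)/d=r-1$. ∎

## 6. The lower bounds

Fix a prime $p$ and put $\Bbbk=\mathbb F_p$. All spaces in this section are manifolds. Cohomology has coefficients in $\Bbbk$ unless stated otherwise.

We work in the bounded derived category of sheaves of $\Bbbk$-vector spaces on a space $X$. For an object $\mathcal A$, we have $H^j(X;\mathcal A)=\operatorname{Hom}(\Bbbk_X,\mathcal A[j])$. The tensor product of morphisms gives the cup product
$$H^i(X;\mathcal A)\otimes H^j(X;\mathcal B)\to H^{i+j}(X;\mathcal A\otimes\mathcal B).$$
See [KS, Chapters I–II] for this formalism. The usual cup-length argument remains valid in this setting, where it is a form of the ghost lemma.

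**Lemma 6.1.** *Let $U_1,\dots,U_m$ be an open cover of $X$. If $\gamma_i\in H^{j_i}(X;\mathcal A_i)$ restricts to zero on $U_i$ for each $i$, then $\gamma_1\cdots\gamma_m=0$.*

*Proof.* Put $Z_i=X\setminus U_i$, and consider the exact sequence $0\to\Bbbk_{U_i}\to\Bbbk_X\to\Bbbk_{Z_i}\to0$, where the outer sheaves are extended by zero. The hypothesis says that $\gamma_i$ vanishes on $\Bbbk_{U_i}$, so $\gamma_i$ factors through $\Bbbk_{Z_i}$. The product therefore factors through $\bigotimes_i\Bbbk_{Z_i}=\Bbbk_{Z_1\cap\dots\cap Z_m}=0$. ∎

### 6.1. Classes that vanish on categorical sets

The classes $A_{ij}$ live on the ordered configuration space and in general do not descend to its quotients. The following construction provides a substitute on the quotient.

Let $\pi\colon\widehat X\to X$ be a finite surjective covering, and let $\omega\in H^d(\widehat X)$. Put $\mathcal N=\pi_*\Bbbk_{\widehat X}$, so that $H^*(X;\mathcal N)=H^*(\widehat X)$. There are two natural morphisms out of $\mathcal N$:

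- Summation over the fibres gives $\operatorname{tr}\colon\mathcal N\to\Bbbk_X$. It induces the transfer $\pi_!\colon H^*(\widehat X)\to H^*(X)$.
- Applying $\pi_*$ to $\omega\colon\Bbbk_{\widehat X}\to\Bbbk_{\widehat X}[d]$ gives $\pi_*\omega\colon\mathcal N\to\mathcal N[d]$. It induces multiplication by $\omega$, up to sign.

Choose a distinguished triangle
$$\mathcal N\xrightarrow{\ (\operatorname{tr},\,\pi_*\omega)\ }\Bbbk_X\oplus\mathcal N[d]\longrightarrow\mathcal M(\pi,\omega)\longrightarrow\mathcal N[1].\tag{2}$$
Define
$$\beta(\pi,\omega)\in H^0\big(X;\mathcal M(\pi,\omega)\big)$$
to be the restriction of the middle arrow to the summand $\Bbbk_X$.

**Lemma 6.2.** *Write $\beta=\beta(\pi,\omega)$.*

*(a) For $a\in H^j(X)$, we have $a\beta=0$ if and only if there is $y\in H^j(\widehat X)$ with $\pi_!y=a$ and $\omega y=0$.*

*(b) Let $f\colon X'\to X$ be a map, and let $(\pi',\omega')$ be the pullback of $(\pi,\omega)$. There is an isomorphism $f^*\mathcal M(\pi,\omega)\cong\mathcal M(\pi',\omega')$ carrying $f^*\beta$ to $\beta(\pi',\omega')$.*

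*(c) If $g\colon\widehat X'\to\widehat X$ is another finite surjective covering, there is a morphism $\mathcal M(\pi g,g^*\omega)\to\mathcal M(\pi,\omega)$ carrying $\beta(\pi g,g^*\omega)$ to $\beta$.*

*(d) The class $\beta$ restricts to zero on every categorical open subset of $X$.*

*Proof.* (a) Up to sign, $a\beta$ is the image of $(a,0)$ in the exact sequence
$$H^j(\widehat X)\xrightarrow{\ y\mapsto(\pi_!y,\ \pm\omega y)\ }H^j(X)\oplus H^{j+d}(\widehat X)\longrightarrow H^j\big(X;\mathcal M(\pi,\omega)\big)$$
obtained from (2).

(b) Direct image along a finite covering commutes with base change, and so does the trace. Thus $f^*$ takes the first arrow of (2) to the corresponding arrow for $(\pi',\omega')$. This identification extends to an isomorphism of triangles.

(c) Let $\operatorname{tr}_g\colon g_*\Bbbk\to\Bbbk$ be the trace of $g$. The projection formula gives
$$\omega\circ\operatorname{tr}_g=\operatorname{tr}_g[d]\circ g_*(g^*\omega).$$
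Put $\mathcal N'=(\pi g)_*\Bbbk$ and $u=\pi_*\operatorname{tr}_g\colon\mathcal N'\to\mathcal N$. By this formula and the transitivity of traces, the square
$$\begin{array}{ccc}
\mathcal N'&\longrightarrow&\Bbbk_X\oplus\mathcal N'[d]\\
{\scriptstyle u}\big\downarrow&&\big\downarrow{\scriptstyle\mathrm{id}\oplus u[d]}\\
\mathcal N&\longrightarrow&\Bbbk_X\oplus\mathcal N[d]
\end{array}$$
commutes. Complete it to a morphism of distinguished triangles. The third component is the required morphism.

(d) Let $U$ be categorical. Then $\pi$ is trivial over $U$. Lifting a null-homotopy of $U\to X$ deforms $\pi^{-1}(U)$ inside $\widehat X$ into one fibre of $\pi$. Since $d\ge1$, the class $\omega$ restricts to zero on $\pi^{-1}(U)$.

Let $y\in H^0(\pi^{-1}(U))$ be the indicator function of one sheet. Then $\pi_!y=1$ and $\omega y=0$. By (b), and by (a) applied over $U$ with $a=1$, we get $\beta|_U=0$. ∎

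### 6.2. One block and one extra point

Let $q$ be a power of $p$, possibly $q=1$, and let $P_q$ be a Sylow $p$-subgroup of $\Sigma_q$. The coefficient module in (C3) is trivial on $P_q$. The covering $F_q/P_q\to F_q/\Sigma_q$ has degree prime to $p$, so it is injective on cohomology with these coefficients. Hence there is a class
$$e_q\in H^{d(q-1)}(BP_q)\quad\text{whose pullback to }F_q/P_q\text{ is nonzero.}\tag{3}$$
For $q=1$ we take $e_q=1$. We also write $e_q$ for the pullback of this class to the quotient of any free $P_q$-space.

Label the points of a configuration in $F_{q+1}$ as $x_0,x_1,\dots,x_q$. Let $P_q$ permute $x_1,\dots,x_q$, and let $\rho_q\colon F_{q+1}\to F_{q+1}/P_q$ be the quotient map.

**Lemma 6.3.** *On $F_{q+1}/P_q$ we have $e_q\cdot\beta(\rho_q,A_{10})\ne0$.*

*Proof.* Suppose that the product is zero. By Lemma 6.2(a) there is $y\in H^*(F_{q+1})$ with
$$(\rho_q)_!\,y=e_q,\qquad A_{10}\,y=0.$$
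Use the basis in (C2), with the labels ordered $0<1<\dots<q$. Write $y=y_0+A_{10}y_1$, where $y_0$ is a combination of basis monomials not containing $A_{10}$. Multiplication by $A_{10}$ takes these monomials to distinct basis monomials. Since $0=A_{10}y=A_{10}y_0$, we get $y_0=0$. So $y=A_{10}y_1$.

Define a $P_q$-map $\sigma\colon F_q\to F_{q+1}$ by adding the point
$$x_0=\big(1+\max_{1\le i\le q}|x_i|,\ 0,\dots,0\big).$$
The vector $x_1-x_0$ then has negative first coordinate, so its direction stays in an open hemisphere. Thus $\sigma^*A_{10}=0$, and therefore $\sigma^*y=0$.

Let $\bar\sigma\colon F_q/P_q\to F_{q+1}/P_q$ be the induced map. The pullback of $\rho_q$ along $\bar\sigma$ is the covering $\rho\colon F_q\to F_q/P_q$. Naturality of the transfer gives
$$e_q=\bar\sigma^*e_q=\bar\sigma^*(\rho_q)_!\,y=\rho_!\,\sigma^*y=0\quad\text{in }H^*(F_q/P_q).$$
This contradicts (3). ∎

### 6.3. Several blocks

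**Proposition 6.4.** *Let $k=q_1+\dots+q_t$, where each $q_i$ is a power of $p$. Let $P=P_{q_1}\times\dots\times P_{q_t}\le\Sigma_k$, and put $s=d(k-t)$. Then*
$$\operatorname{secat}(F_k\to F_k/P)\ge s,\qquad\operatorname{cat}(F_k/P)\ge s+t-1.$$

*Proof.* Put $X=F_k/P$, with quotient map $\pi\colon F_k\to X$. Let $e\in H^s(X)$ be the pullback of $e_{q_1}\times\dots\times e_{q_t}\in H^s(BP)$. For $2\le i\le t$, let $a_i=q_1+\dots+q_{i-1}+1$ be the first label of the $i$-th block, and put
$$\beta_i=\beta(\pi,A_{a_i,1}).$$
We claim that
$$e\,\beta_2\cdots\beta_t\ne0.\tag{4}$$

**Step 1: nested configurations.** Define an insertion map $F_m\times F_{q+1}\to F_{m+q}$ by
$$\big((z_1,\dots,z_m),(x_0,\dots,x_q)\big)\longmapsto(x_0+\delta z_1,\dots,x_0+\delta z_m,\ x_1,\dots,x_q),$$
where
$$\delta=\frac{\min_{1\le i\le q}|x_i-x_0|}{2\,(1+\max_j|z_j|)}.$$
It replaces $x_0$ by a small copy of the configuration $z$, and it is $\Sigma_m\times\Sigma_q$-equivariant. Starting with $F_{q_1}$ and inserting successively, we obtain a $P$-map
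$$\tilde f\colon E:=F_{q_1}\times F_{q_2+1}\times\dots\times F_{q_t+1}\longrightarrow F_k.$$

At the stage where the $i$-th block is added, the vector from point $1$ to point $a_i$ is $x_1-x_0-\delta z_1$. Since $|\delta z_1|<|x_1-x_0|$, it is linearly homotopic to $x_1-x_0$ through nonzero vectors. Later insertions do not change its direction. Therefore
$$\tilde f^*A_{a_i,1}=\operatorname{pr}_i^*A_{10}\qquad(2\le i\le t).\tag{5}$$

**Step 2: proof of (4).** Put $X_1=F_{q_1}/P_{q_1}$, and $X_i=F_{q_i+1}/P_{q_i}$ for $i\ge2$. The map $\tilde f$ induces
$$f\colon X':=E/P=X_1\times\dots\times X_t\longrightarrow X.$$
The pullback of $\pi$ along $f$ is the product covering $E\to X'$. In particular, $f^*e=e_{q_1}\times\dots\times e_{q_t}$.

For $i\ge2$, put $\beta_i'=\beta(\rho_{q_i},A_{10})$, a class on $X_i$. The covering $E\to X'$ factors through the covering
$$X_1\times\dots\times X_{i-1}\times F_{q_i+1}\times X_{i+1}\times\dots\times X_t\longrightarrow X',$$
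which is the pullback of $\rho_{q_i}$ along $\operatorname{pr}_i$. By (5), the class $\tilde f^*A_{a_i,1}$ is pulled back from the class $\operatorname{pr}_i^*A_{10}$ on this intermediate covering space. By Lemma 6.2(b) and (c), there is thus a morphism of coefficient complexes on $X'$ that carries $f^*\beta_i$ to $\operatorname{pr}_i^*\beta_i'$.

The tensor product of these morphisms carries $f^*(e\,\beta_2\cdots\beta_t)$, up to sign, to the external product
$$e_{q_1}\times(e_{q_2}\beta'_2)\times\dots\times(e_{q_t}\beta'_t).\tag{6}$$
Each factor is nonzero, by (3) and Lemma 6.3.

The Künneth isomorphism applies to (6). Indeed, each $X_i$ has the homotopy type of a finite complex, so cellular cochains give the isomorphism for local systems of finite rank over the field $\Bbbk$. The five lemma extends it to the cones in (2). Hence (6) is nonzero, and (4) follows.

**Step 3: conclusion.** By (4), $e\ne0$. Hence $\operatorname{secat}\pi\ge s$ by (S1).

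Suppose that $X$ is covered by $s+t-1$ categorical open sets. Let $V$ be the union of $s$ of them, and call the others $U_2,\dots,U_t$. If $s=0$, then $V$ is empty. Otherwise the restriction of $\pi$ over $V$ has sectional category at most $s-1$, because $\pi$ has a section over each categorical set. In either case $e|_V=0$, using (S1).

By Lemma 6.2(d), $\beta_i|_{U_i}=0$ for $2\le i\le t$. Lemma 6.1 now gives $e\,\beta_2\cdots\beta_t=0$, contradicting (4). So at least $s+t$ categorical open sets are needed to cover $X$, that is, $\operatorname{cat}X\ge s+t-1$. ∎

## 7. Proof of the main theorems

The upper bounds in Theorem B are Proposition 4.2 and Corollary 5.2.

For the lower bounds, choose a prime $p$ with $\sum_jD_p(k_j)=r$. Let $q_1,\dots,q_r$ be the corresponding block sizes from Section 4. Then
$$P=P_{q_1}\times\dots\times P_{q_r}\le Y_p\le Y.$$
By (S2) and Proposition 6.4 with $t=r$,
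$$\operatorname{secat}(F_k\to F_k/Y)\ge d(k-r),\qquad\operatorname{cat}(F_k/Y)\ge d(k-r)+r-1.$$
This proves Theorem B, and with it Theorem A. ∎

**The size of $r(k)$.** The first integer with $r(k)=2$ is $6$, and the first with $r(k)=3$ is $15$. For every fixed $R$, the set $\{k:r(k)\le R\}$ has density zero. To see this, count the integers $k\le x$ with $D_p(k)\le R$ according to the size of $p$.

- A prime $p\le\sqrt x$ accounts for at most $(2+\log_2x)^R$ of them, since each is a sum of at most $R$ powers of $p$.
- A prime with $\sqrt x<p\le x$ accounts for at most $(R+1)^2$ of them, since each has at most two base-$p$ digits.
- The primes $p>x$ together account for at most $R$ of them.

There are $o(x)$ primes up to $x$, so the total is $o(x)$. Thus the gap $\operatorname{cat}B(\mathbb R^n,k)-\operatorname{secat}\pi^n_k=r(k)-1$ exceeds any fixed bound for almost all $k$. For $n\ge3$, so does the amount by which Roth's conjecture fails.
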